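\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mm}{\mathtt m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Instability of QHD on irrational tori]{Polynomial-time instability of the quantum hydrodynamic system on irrational tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
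On a generic irrational torus the rest state of the quantum hydrodynamic system is non-resonant, and small solutions are known to stay small in $H^s$ for very long times. We prove that this stability is only temporary. On almost every rectangular torus of dimension $d\ge2$, for all $s>1$ and $K>1$, there are smooth vacuum-free solutions whose $H^s$ norm grows from $\e$ to $K\e$. For small $\e$ this happens before the time $\e^{-44s}$. Thus the rest state is Lyapunov unstable, and at fixed regularity its stability time is polynomial. It also follows that the defocusing cubic Schr\"odinger equation has arbitrarily large norm growth from arbitrarily small data on almost every rectangular torus. The resonances which drive the growth are created by the solution itself. Their two ingredients are: (i) chains of almost rectangles in the frequency lattice, each with a vertex close to a coordinate axis; (ii) finitely many weakly excited low modes, whose actions cancel the frequency mismatches exactly.
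\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$, $\nu\in[1,2]^d$ and $\T^d_\nu:=\prod_{i=1}^d\R/2\pi\nu_i\Z$. This paper concerns small solutions on $\T^d_\nu$ of the quantum hydrodynamic system
\begin{equation}\tag{QHD}\label{QHD}
\left\{\begin{aligned}
\pa_t\rho&=-\operatorname{div}\big((\mm+\rho)\nabla\phi\big),\\
\pa_t\phi&=-\tfrac12|\nabla\phi|^2-g(\mm+\rho)+\frac{\kappa\,\Delta\rho}{\mm+\rho}-\frac{\kappa\,|\nabla\rho|^2}{2(\mm+\rho)^2}.
\end{aligned}\right.
\end{equation}
Here $\mm,\kappa>0$, the density $\mm+\rho$ is positive with mean $\mm$, and $g\in C^\infty(\R_+;\R)$ vanishes at $\mm$. We assume
\begin{equation}\label{hyp}
g'(\mm)>0,\qquad (rg)''|_{r=\mm}\ne0,\qquad (r^2g')''|_{r=\mm}\ne0 .
\end{equation}
The first condition makes $(\rho,\phi)=(0,0)$ an elliptic equilibrium. The other two say that the cubic and quartic interactions of short waves do not vanish. All three hold for $g(r)=r^\sigma-\mm^\sigma$, $\sigma>0$. The size of a state is measured by
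\[
\|(\rho,\phi)\|_s:=\|\rho\|_{H^s}+\|\phi-\Pi_0\phi\|_{H^s},
\]
where $\Pi_0$ is the mean value.

Feola, Iandoli and Murgante \cite{FIM} proved that for $d=2,3$, almost every $\nu$ and large $s$, data of size $\e$ remain of size $O(\e)$ up to times $\e^{-1-1/(d-1)+}$. For generic tori, Bambusi, Feola and Montalto \cite{BFM} reached the time $\e^{-r}$ for any $r$, provided $s\ge s(r)$. These results leave open whether the bound holds for all times, and whether $s$ has to grow with $r$. The following theorem answers both questions.

\begin{theorem}\label{main}
Let $d\ge2$, $\mm,\kappa>0$, and assume \eqref{hyp}. For almost every $\nu\in[1,2]^d$, every $s>1$ and every $K>1$ there is $\e_0>0$ with the following property. For each $\e\in(0,1]$ there are $T>0$ and a solution $(\rho,\phi)\in C^\infty([0,T]\times\T^d_\nu)$ of \eqref{QHD} such that
\begin{equation}\label{growth}
\|(\rho,\phi)(0)\|_s\le\e,\qquad \|(\rho,\phi)(T)\|_s\ge K\e,\qquad
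\sup_{[0,T]\times\T^d_\nu}|\rho|\le\frac{\mm\e}{2}.
\end{equation}
If $\e\le\e_0$, one can take $T\le\e^{-44s}$.
\end{theorem}

Since $K$ may be chosen after $\e$, every $H^s$ neighbourhood of the rest state contains orbits which leave any given ball. The last assertion shows that an estimate $\|(\rho,\phi)(t)\|_s\le C\e$ for $t\le\e^{-r}$ cannot hold for all small data when $r\ge44s$, whatever the constant $C$. The condition $s>1$ cannot be relaxed to $s\geq1$, because the conserved energy controls the $H^1$ norm.

\smallskip\noindent
\textbf{The cubic Schr\"odinger equation.}
The same proof applies to
\begin{equation}\label{cubic}
\ii\pa_t\Psi=-\Delta\Psi+|\Psi|^2\Psi,\qquad x\in\T^d_\nu .
\end{equation}

\begin{corollary}\label{cor}
Let $d\ge2$. For almost every $\nu\in[1,2]^d$ the following holds for $\mm=0$ and for almost every $\mm>0$. Given $s>1$ and $\e,K>0$, there is a smooth solution of \eqref{cubic} on an interval $[0,T]$ with
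\[
\|\Psi(0)-\sqrt\mm\|_{H^s}\le\e,\qquad \|\Psi(T)\|_{H^s}\ge K .
\]
\end{corollary}

\smallskip\noindent
\textbf{Notation.}
We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. The large parameter of the proof is a power of two $N$. Implicit constants never depend on $N$, $\e$ or time, and $o(1)$ refers to $N\to\infty$. We set $z^+:=z$ and $z^-:=\bar z$. The measure on $\T^2:=(\R/2\pi\Z)^2$ has total mass one.

\bigskip
\textbf{Ideas of the proof.}
The Madelung transform turns \eqref{QHD} into a semilinear Schr\"odinger equation near a constant solution. Its linear frequencies are
\[
\omega(j)=\sqrt{|j|^4+2\beta|j|^2},\qquad |j|^2=j_1^2+\alpha j_2^2 .
\]
A mode of frequency $N$ which is small in $H^s$ has amplitude at most $N^{-s}$. Four such modes exchange energy only if their frequencies match up to an error $N^{-2s}$. For generic $(\alpha,\beta)$ and large $s$ this never happens in a nontrivial way.

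We therefore ask only for a mismatch $O(N^{-1/8})$, and remove it by a nonlinear effect. A low mode $(k,0)$ with action $I_k$ shifts the frequencies of most high modes by the same amount $L_kI_k$, up to a small error. A high mode $(v,y)$ with bounded $v$ receives an additional shift of order $I_k$, which depends on $v$. Suppose that each quartet has one vertex of this kind. Then actions of size $N^{-1/10}$ on finitely many fixed modes cancel all the mismatches, and they cost almost nothing in $H^s$. The quartets are arranged in a chain, along which one wave absorbs $G$ others in turn. This multiplies the $H^s$ norm by $G^{(s-1)/2}$.

The transfer takes a time $N^{2s}$, much longer than the nonlinear time of the low modes, so the rest of the solution has to be controlled. The second Melnikov conditions fail. To bound the $L^2$ norm of the remaining modes, however, we only need to remove the terms which create these modes singly or in pairs. We do so by counting lattice points in thin annuli. Higher norms are then recovered by interpolation with a crude polynomial bound.

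\bigskip
\textbf{Some comments.}
Norm growth along chains of resonant rectangles goes back to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, who proved the case $\mm=0$ of Corollary \ref{cor} for the square torus. On that torus Chen \cite{Chen} has recently constructed unbounded orbits. On irrational tori the exact resonances needed in \cite{CKSTT} are missing, see \cite{SW}. Giuliani and Guardia \cite{GG} replaced them by quasi-resonances. For almost every torus they obtained growth by any factor, from data which are not small in $H^s$. For small data their result concerns a null set of tori. Quasi-linear equations are treated in \cite{CGIS}.

Near non-zero constant solutions on the square torus, long time stability is due to Faou, Gauckler and Lubich \cite{FGL}, and instability in $H^s$ for $0<s<1$ to Hani \cite{Hani}; see also \cite{GHHMP}. For $s>1$, the papers \cite{GHHMP,GS} give growth from data which are close to the constant solution in a weak norm only. Giuliani and Scandone \cite{GS} list the instability of the constant states of \eqref{QHD} in $H^s$, $s>1$, as an open problem. Theorem \ref{main} solves it on almost every rectangular torus.

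Some tools are borrowed. The elimination of the zero mode is from \cite{FGL}. Direction-dependent frequency shifts near one-dimensional solutions were computed in \cite{MP}. The proof of Lemma \ref{ortho} follows the method of \cite{Bou}. The idea of normalizing only the terms which change a low norm appears in \cite{BFG}, and the modified energy of Section \ref{sec:energy} is of the type used in \cite{PTV}.

The constant $44$ is not optimized. Our solutions stay away from vacuum, and we do not decide whether small solutions of \eqref{QHD} are always global.

\section{From (\ref{QHD}) to a system of oscillators}

\subsection{Madelung transform}
It is enough to consider solutions which depend only on $(x_1,x_2)$. Set
\begin{equation}\label{param}
\alpha:=\frac{\nu_1^2}{\nu_2^2},\qquad f(r):=\frac{\nu_1^2}{2\kappa}\,g(\mm r),\qquad \beta:=f'(1)>0 .
\end{equation}
From now on $\nabla=(\pa_1,\sqrt\alpha\,\pa_2)$, $\Delta=\pa_1^2+\alpha\pa_2^2$, and frequencies are measured with
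\[
\langle j,j'\rangle:=j_1j_1'+\alpha j_2j_2',\qquad |j|^2:=\langle j,j\rangle .
\]
Let $\psi$ be a smooth solution of
\begin{equation}\label{NLS}
\ii\pa_t\psi=-\Delta\psi+f(|\psi|^2)\psi,\qquad x\in\T^2,\qquad \int|\psi|^2=1,
\end{equation}
which at each time is uniformly close to a constant of modulus one. Then
\[
\sqrt{\mm+\rho}\;e^{\ii\phi/(2\sqrt\kappa)}=\sqrt\mm\;\psi\big(\sqrt\kappa\,t/\nu_1^2,\;x_1/\nu_1,\;x_2/\nu_2\big)
\]
defines a smooth solution of \eqref{QHD}, see \cite[Section 2]{FIM}. Only the values of $f$ near $1$ matter, so we may assume $f\in C_c^\infty(\R)$. Smooth solutions of \eqref{NLS} then persist as long as they are bounded. By \eqref{hyp},
\begin{equation}\label{f34}
f_3:=2f'(1)+f''(1)\ne0,\qquad f_4:=2f'(1)+4f''(1)+f'''(1)\ne0 .
\end{equation}

\subsection{Elimination of the zero mode}
Write
\begin{equation}\label{zero}
\psi=e^{\ii\theta(t)}\Big(\sqrt{1-\|u\|_{L^2}^2}+u\Big),\qquad u=\sum_{j\in\Z^2\setminus\{0\}}u_je^{\ii j\cdot x}.
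\end{equation}
Let $F'=f$, $F(1)=0$, and $\cF(v):=F(|1+v|^2)$. As in \cite{FGL,FIM}, $u$ solves $\ii\dot u_j=\pa_{\bar u_j}H$ with
\[
H=\sum_j|j|^2|u_j|^2+\int\cF\Big(\sqrt{1-\|u\|_{L^2}^2}-1+u\Big).
\]

\begin{lemma}\label{equiv}
Let $s>1$. If $\|u\|_{L^\infty}$ is small enough, then $\|(\rho,\phi)\|_s\simeq\|u\|_{H^s}$.
\end{lemma}

\begin{proof}
The function $v:=\sqrt{1-\|u\|_{L^2}^2}-1+u$ satisfies $\|v\|_{H^s}\simeq\|u\|_{H^s}$. The map $v\mapsto(|1+v|^2-1,\arg(1+v))$ is a local diffeomorphism of the plane which fixes $0$. By Moser's composition estimate it preserves $H^s$ norms up to constants, for functions small in $L^\infty$. Finally, the mean of $\arg(1+v)$ is $O(\|v\|_{L^2}^2)$, since $\operatorname{Im}v$ has mean zero.
\end{proof}

\subsection{Taylor expansion of the Hamiltonian}
Define symplectic coordinates $z=(z_j)_{j\ne0}$ by
\begin{equation}\label{bog}
u_j=z_j\cosh\vartheta_j-\bar z_{-j}\sinh\vartheta_j,\qquad e^{-2\vartheta_j}=\frac{|j|^2}{\omega(j)},\qquad
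\omega(j):=\sqrt{|j|^4+2\beta|j|^2}.
\end{equation}
The quadratic part of $H$ becomes $H_2=\sum\omega(j)|z_j|^2$. We have
\begin{equation}\label{asym}
\omega(j)=|j|^2+\beta+O(|j|^{-2}),\qquad \pa_\beta\omega(j)=1+O(|j|^{-2}),\qquad\vartheta_j=O(|j|^{-2}).
\end{equation}
We use the norms $\ell^1$, $\ell^2$ and $\|z\|_{h^\sigma}^2:=\sum|j|^{2\sigma}|z_j|^2\simeq\|u\|^2_{H^\sigma}$.

A \emph{monomial} is a product $z_{j_1}^{\sigma_1}\cdots z_{j_n}^{\sigma_n}$ with indices $j_i\in\Z^2\setminus\{0\}$ and $\sum\sigma_ij_i=0$. Its \emph{divisor} is $\sum\sigma_i\omega(j_i)$. Bounds on divisors always refer to their absolute value. If $P$ is a real-valued sum of monomials of degree $n$, we denote by $\|P\|$ the supremum of the moduli of its coefficients.

Every Taylor term $H_n$, $n\geq3$, is a finite combination of expressions $\|u\|_{L^2}^{2k}\int u^p\bar u^q$. By Taylor's formula, applied pointwise in $x$, for any $R$ and for small $\|z\|_{\ell^1}$,
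\begin{equation}\label{taylor}
H=H_2+\sum_{n=3}^RH_n+H_{>R},\qquad\|H_n\|\lesssim1,\qquad\|\pa_{\bar z}H_{>R}\|_{\ell^2}\lesssim\|z\|_{\ell^1}^R .
\end{equation}
Note that $\pa_v^2\pa_{\bar v}\cF(0)=f_3$ and $\pa_v^2\pa_{\bar v}^2\cF(0)=f_4$. Therefore
\begin{equation}\label{H34}
\begin{aligned}
H_3&=\int\frac{f_3}2(u+\bar u)|u|^2+\frac{f''(1)}6(u^3+\bar u^3),\\
H_4&=\int\Big(\frac{f_4}4|u|^4+\operatorname{Re}(c_1u^3\bar u+c_2u^4)\Big)+c_3\|u\|_{L^2}^2\operatorname{Re}\int u^2+c_4\|u\|_{L^2}^4,
\end{aligned}
\end{equation}
with real constants $c_1,\dots,c_4$ whose values play no role.

\section{Small divisors}\label{sec:div}

In this section we select the modes to be excited. Let $G\ge1$ and $M\ge3$ be integers. The \emph{low} modes are
\[
\cK:=\{iM\pm1:\ 1\le i\le G\},
\]
where an integer $k$ is identified with $(k,0)\in\Z^2$. The \emph{high} modes form a set $\Lambda=\{n_\lambda\}_{\lambda\in V}\subset\Z^2$, labelled by
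\[
V:=\{\sa_0,\dots,\sa_G,\ \sbb_1,\dots,\sbb_G,\ \scc_1,\dots,\scc_G\}.
\]
All other modes are called \emph{normal}. The interactions to be made resonant are $\sa_{i-1}+\sbb_i\to\sa_i+\scc_i$. Accordingly, with $(e_\lambda)$ the canonical basis of $\Z^V$, we put
\[
r_i:=e_{\sa_{i-1}}+e_{\sbb_i}-e_{\sa_i}-e_{\scc_i},\qquad\cM:=\Z r_1+\dots+\Z r_G,
\]
and write $\equiv$ for congruence modulo $\cM$. The entries of an element of $\cM$ add up to zero. A non-zero element $\ell=\sum t_ir_i$ has $|\ell|_1\ge2+2\sum|t_i|$, so the only ones with $|\ell|_1\le4$ are the $\pm r_i$.

Given a monomial, let $\ell\in\Z^V$ and $\ell'\in\Z^\cK$ count its high and low factors with their signs. The monomial is called \emph{resonant} if it has no normal factor, $\ell'=0$ and $\ell\in\cM$. Finally set
\[
\gamma_N:=\exp\big(-\log N/\sqrt{\log\log N}\,\big)=N^{-o(1)} .
\]

\begin{proposition}{\bf (Choice of the frequencies).}\label{freq}
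There is a set $\mathfrak A\subset(0,\infty)^2$ of full measure with the following property. Let $(\alpha,\beta)\in\mathfrak A$, $G\ge1$, $M\ge3$, $R\ge4$, $\eta>0$. There is $c>0$ such that for every large $N\in2^{\mathbb N}$ one can choose $\Lambda$ as follows.
\begin{itemize}
\item[(P1)] $|n_{\sa_0}|,|n_{\sbb_i}|\le2N$, $|n_{\scc_i}|\le\eta N$ and $|n_{\sa_G}|\ge\sqrt G\,N$. The first coordinate of $n_{\scc_i}$ is $iM$. All the other coordinates of the points $n_\lambda$ have modulus at least $cN$, and $|n_\lambda-n_\mu|\ge cN$ for $\lambda\ne\mu$.
\item[(P2)] $\sum_\lambda(r_i)_\lambda n_\lambda=0$ and $|\sum_\lambda(r_i)_\lambda\,\omega(n_\lambda)|\le c^{-1}N^{-1/8}$ for all $i$.
\item[(P3)] A non-resonant monomial of degree $\le R$ with at most one normal factor has divisor $\ge c$. A cubic monomial with at least two high factors has divisor $\ge cN^2$.
\item[(P4)] A monomial of degree $\le R$ with exactly two normal factors, of equal sign, and at most one high factor has divisor $\ge\gamma_N$.
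\item[(P5)] Let $n,n'\in\Lambda$ and $\sigma=\pm$. If a monomial $z_n\bar z_p\bar z_q$ has divisor $<c$ and $q+\sigma n'\neq0$, then $z_nz_{n'}^\sigma\bar z_p\bar z_{q+\sigma n'}$ has divisor $\ge\gamma_N$.
\end{itemize}
\end{proposition}

The proof is given in Subsection \ref{sec:prooffreq}, after a geometric and an arithmetic lemma.

\subsection{Chains of rectangles}
Let $\perp$ be the rotation by a right angle in $(\R^2,\langle\cdot,\cdot\rangle)$. A \emph{chain} is a point $x\in(\R^2)^V$ of the form
\[
x_{\scc_i}=(0,y_i),\quad x_{\sa_i}=x_{\sa_{i-1}}+h_i,\quad x_{\sbb_i}=x_{\scc_i}+h_i,\qquad
h_i:=t_i\xi_i^\perp,\quad\xi_i:=x_{\sa_{i-1}}-x_{\scc_i}.
\]
It depends polynomially on the free parameters $(x_{\sa_0},y,t)\in\R^{2+2G}$. For $\ell\in\Z^V$ let
\[
P_\ell(x):=\sum\ell_\lambda x_\lambda,\qquad D_\ell(x):=\sum\ell_\lambda|x_\lambda|^2-|P_\ell(x)|^2 .
\]
On chains, these functions depend only on the class of $\ell$ modulo $\cM$.

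\begin{lemma}\label{chain}
$(i)$ If $P_\ell$ vanishes on all chains, then $\ell\equiv0$.

$(ii)$ If $D_\ell$ vanishes on all chains, then $\ell\equiv0$ or $\ell\equiv e_\lambda$ for some $\lambda$.
\end{lemma}

\begin{proof}
We use induction on $G$, the case $G=0$ being clear. Adding a multiple of $r_G$, we may write $\ell=\tilde\ell+b\,e_{\sbb_G}+c\,e_{\scc_G}$, where $\tilde\ell$ involves only the labels of the shorter chain. Put $A:=x_{\sa_{G-1}}$ and $Y:=(0,y_G)$, so that
\[
P_\ell=P_{\tilde\ell}+(b+c)Y+b\,t_G(A-Y)^\perp .
\]
In $(i)$, the dependence on $t_G$ and $y_G$ forces $b=c=0$, and the induction applies.

In $(ii)$, the coefficient of $t_G^2$ gives $b=b^2$. Suppose first that $b=0$. Then
\[
D_\ell=D_{\tilde\ell}-2c\langle P_{\tilde\ell},Y\rangle+(c-c^2)|Y|^2,
\]
so $D_{\tilde\ell}$ vanishes and $c\in\{0,1\}$. If $c=0$ we are done. If $c=1$, the second coordinate of $P_{\tilde\ell}$ vanishes identically. This rules out $\tilde\ell\equiv e_\lambda$, because chains can be translated vertically. Hence $\ell\equiv e_{\scc_G}$.

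Suppose now that $b=1$. The coefficient of $t_G$ gives $\det(P_{\tilde\ell}+cY,A-Y)=0$ for all $y_G$. Thus $P_{\tilde\ell}+cA$ is both vertical and parallel to $A$, and so it vanishes identically. By $(i)$, $\tilde\ell\equiv-c\,e_{\sa_{G-1}}$. Taking $t_G=y_G=0$ we get $c+c^2=0$. Hence $\ell\equiv e_{\sbb_G}$ or $\ell\equiv e_{\sa_G}$.
\end{proof}

\subsection{Almost orthogonal lattice vectors}
We use four classical facts, see \cite{IK,Hux}.
\begin{itemize}
\item[(a)] Weyl's bound $|\zeta(\frac12+\ii t)|\lesssim_\varsigma(1+|t|)^{1/6+\varsigma}$ holds for every $\varsigma>0$.
\item[(b)] $\int_{-U}^U|\sum_{n\le L}a_nn^{\ii t}|^2dt\lesssim(U+L)\sum|a_n|^2$.
\item[(c)] A positive integer of size $O(N^2)$ has at most $d_N$ divisors. Here and below $d_N$ stands for any quantity of the form $\exp(C\log N/\log\log N)$.
\item[(d)] The number of $j\in\Z^2$ with $|j|\le r$ is $\pi r^2/\sqrt\alpha+O(1+r^{2/3})$.
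\end{itemize}

\begin{lemma}\label{ortho}
The following holds for almost every $\alpha>0$. Let $\xi^*,h^*\in\R^2$ have non-zero coordinates, with $\langle\xi^*,h^*\rangle=0$, and let $\sigma>0$. There are $\sigma'\in(0,\sigma)$ and $C>0$ such that, for every large $N\in2^{\mathbb N}$, all but at most $N^{6/7}$ of the integers $X$ with $|X/N-\xi_1^*|<\sigma'$ have this property: among the pairs $(\xi,h)\in\Z^2\times\Z^2$ with
\[
\xi_1=X,\qquad|\xi/N-\xi^*|+|h/N-h^*|<\sigma,\qquad|\langle\xi,h\rangle|\le CN^{-1/8},
\]
the first coordinate of $h$ takes more than $N^{6/7}$ values.
\end{lemma}

\begin{proof}
After changing signs, we have to solve $|Xm-\alpha pq|\lesssim N^{-1/8}$ in positive integers. The point $(X,m,p,q)/N$ must be near a given point $(X^*,m^*,p^*,q^*)$ with $X^*m^*=\alpha p^*q^*$.

Fix a countable family of non-negative functions in $C_c^\infty(0,\infty)$ such that, for every point and every neighbourhood of it, some member is positive at the point and supported in the neighbourhood. Let $w_1,w_2,w_3$ be in this family. Fix a non-negative $\chi\in C_c^\infty(-1,1)$ with integral one, put $U:=N^{17/8}$, and define
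\[
S(x):=\sum_{m,p,q}w_1\Big(\frac mN\Big)w_2\Big(\frac pN\Big)w_3\Big(\frac qN\Big)\,\chi\Big(U\Big(x-\log\frac{Nm}{pq}\Big)\Big).
\]
Let $S_0$ be the same expression with the sum over $m$ replaced by an integral. The Fourier transform of $S-S_0$ is $U^{-1}\hat\chi(t/U)E(-t)W_2(t)W_3(t)$, where
\[
W_i(t):=\sum_nw_i(n/N)(n/N)^{\ii t},\qquad E(t):=W_1(t)-N\int w_1(v)v^{\ii t}dv .
\]
By Mellin inversion, $W_1(t)=\frac1{2\pi\ii}\int_{\operatorname{Re}z=2}\tilde w_1(z)N^{z-\ii t}\zeta(z-\ii t)\,dz$, where $\tilde w_1$ is the Mellin transform of $w_1$. Move the line to $\operatorname{Re}z=1/2$. The residue is the term subtracted in $E$, so (a) gives $|E(t)|\lesssim_\varsigma N^{1/2}(1+|t|)^{1/6+\varsigma}$. By (b) and (c), $\int_{-U'}^{U'}|W_2W_3|^2\le U'N^{2+o(1)}$ for $U'\ge U$. Plancherel's theorem and the decay of $\hat\chi$ yield
\[
\|S-S_0\|_{L^2(\R)}^2\le N^{3+o(1)}U^{-2/3}.
\]
Hence the set $\mathcal B_N:=\{|S-S_0|\ge N^3/(U\log N)\}$ has measure at most $N^{-3+o(1)}U^{4/3}=N^{-1/6+o(1)}$.

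Call $X$ exceptional if $\log(\alpha N/X)\in\mathcal B_N$. For a fixed integer $Q$, the number of exceptional $X\le QN$ has integral at most $N^{5/6+o(1)}$ over $\alpha\in(0,Q)$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $\alpha$ this number is at most $N^{6/7}$ for all large $N\in2^{\mathbb N}$. We discard the countably many null sets which correspond to the choices of $Q,w_1,w_2,w_3$.

Now take the $w_i$ positive at $m^*,p^*,q^*$, with small supports. For $x$ near $\log(m^*/p^*q^*)=\log(\alpha/X^*)$ we have $S_0(x)\gtrsim N^3/U=N^{7/8}$. If $X$ is not exceptional and $X/N$ is near $X^*$, it follows that $S(\log(\alpha N/X))\gtrsim N^{7/8}$. Every term of this sum is bounded, and every non-zero term satisfies $|Xm-\alpha pq|\lesssim N^2/U=N^{-1/8}$. By (c), each $m$ occurs in at most $d_N$ such terms. So $m$ takes at least $N^{7/8-o(1)}>N^{6/7}$ values.
\end{proof}

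\subsection{Proof of Proposition \ref{freq}}\label{sec:prooffreq}
We may restrict $\eta$ and $c$ to rational values. The set of $(\alpha,\beta)$ for which the conclusion holds is then a Borel set. It is thus enough to fix an irrational $\alpha$ as in Lemma \ref{ortho}, the numbers $G,M,R,\eta$, and a compact interval $J\subset(0,\infty)$, and to treat almost every $\beta\in J$. The set $\Lambda$ will not depend on $\beta$.

\smallskip\noindent\emph{Step 1. A chain in the lattice.}
The chain with $x_{\sa_0}=(1,0)$, $y=0$, $t_i=i^{-1/2}$ has $|x_{\sa_i}|^2=i+1$ and $|x_{\sbb_i}|=1$. Perturb its parameters away from the zeros of finitely many non-zero polynomials. By Lemma \ref{chain} we get a chain $x^*$, whose vectors $\xi_i^*,h_i^*$ have non-zero coordinates, and a closed ball $\mathcal O\subset(\R^2)^V$ around $x^*$ on which:
\begin{itemize}
\item $|x_{\sa_0}|,|x_{\sbb_i}|<2$, $|x_{\scc_i}|<\eta$, $|x_{\sa_G}|>\sqrt G$;
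\item no coordinate vanishes, except possibly the first coordinates of the $x_{\scc_i}$;
\item if $|\ell|_1\le R$, then $P_\ell\ne0$ unless $\ell\equiv0$, and $D_\ell\ne0$ unless $\ell\equiv0$ or $\ell\equiv e_\lambda$.
\end{itemize}

Apply Lemma \ref{ortho} to $(\xi_i^*,h_i^*)$ for $i=G,\dots,1$, with radii $\sigma_G$ small and $\sigma_i=\sigma_{i+1}'/2$. Start from an integer $X_1$ which has the property of that lemma for $i=1$. Given such an $X_i$, choose a corresponding pair $(\xi_i,h_i)$ so that, if $i<G$,
\[
X_{i+1}:=X_i+(h_i)_1-M
\]
has the property for the index $i+1$. This is possible: $X_{i+1}$ lies in the required interval, and it can take more values than there are exceptions. For $y_0\in\Z$ define
\[
n_{\sa_0}:=(X_1+M,y_0),\quad n_{\scc_i}:=n_{\sa_{i-1}}-\xi_i,\quad n_{\sa_i}:=n_{\sa_{i-1}}+h_i,\quad n_{\sbb_i}:=n_{\scc_i}+h_i .
\]
The first coordinate of $n_{\scc_i}$ is $iM$. Moreover $(n_\lambda/N)_\lambda\in\mathcal O$ for all $y_0$ in an interval $\mathcal Y$ of length $\simeq N$. This gives (P1). Since $\sum_\lambda(r_i)_\lambda|n_\lambda|^2=-2\langle\xi_i,h_i\rangle$, (P2) follows from \eqref{asym}.

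\smallskip\noindent\emph{Step 2. Choice of $y_0$.}
Changing $y_0$ translates $\Lambda$ vertically. Let $C_0$ be a large constant, depending on $\alpha,G,M,R,J$, and set
\[
\mathcal S(n):=\{p\in\Z^2:\ \big||p|^2-|n|^2\big|\le C_0\}.
\]
We claim that $y_0\in\mathcal Y$ can be chosen so that, for all $n,n'\in\Lambda$,
\begin{gather}
\#\mathcal S(n+(k,0))\le d_N\quad\text{for }|k|\le C_0,\label{S1}\\
q\in\Z^2,\quad|\langle q,n-q\rangle|\le C_0,\quad|\langle q,n'\rangle|\le C_0\quad\Longrightarrow\quad q_2=0.\label{S2}
\end{gather}

For \eqref{S1}, fix $X=O(N)$ and count the triples $(y,p_1,p_2)$ with $y=O(N)$ and
\[
|X^2-p_1^2+\alpha(y^2-p_2^2)|\le C_0 .
\]
Each of the $O(N)$ values of $p_1$ leaves $O(1)$ values for $y^2-p_2^2$. A non-zero value is taken at most $d_N$ times. The value zero is taken $O(N)$ times, but it is allowed for only $O(1)$ values of $p_1$. So the average of $\#\mathcal S(n+(k,0))$ over $\mathcal Y$ is at most $d_N$, and \eqref{S1} holds on at least half of $\mathcal Y$.

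For \eqref{S2}, note that $e:=n-n'$ does not depend on $y_0$. The two inequalities imply $\big||2q-e|^2-|e|^2\big|\le8C_0$. By (d), this leaves $O(N^{2/3})$ values of $q$. If $q_2\ne0$, then $|\langle q,n'\rangle|\le C_0$ holds for only $O(1)$ values of $y_0$. So \eqref{S2} fails for $O(N^{2/3})$ values of $y_0$, and the claim follows.

\smallskip\noindent\emph{Step 3. Proof of {\rm(P3)}.}
The functions $1$, $\beta$ and $\omega(j)$, for distinct values of $|j|$, are analytic in $\beta>0$. They are linearly independent, since the $\omega(j)$ have distinct branch points. We discard the countable set of zeros of their non-constant integer combinations, and of the derivatives of these combinations. The remaining $\beta$ are called \emph{generic}. For generic $\beta$, \eqref{asym} gives
\begin{equation}\label{nonint}
\inf_{k\in\Z\setminus\{0\}}\operatorname{dist}(\omega(k),\Z)>0 .
\end{equation}
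We write $\ell'\cdot\omega:=\sum_\cK\ell'_k\omega(k)$ and $\pi':=\sum_\cK\ell_k'\,(k,0)$. Only finitely many $\ell,\ell'$ occur, independently of $N$.

Consider a monomial with no normal factor. The momentum condition gives $\sum\ell_\lambda n_\lambda=O(1)$, so $\ell\equiv0$. By (P2) the divisor is $\ell'\cdot\omega+o(1)$, which is bounded away from zero unless $\ell'=0$.

Next let there be one normal factor. After conjugation it is $\bar z_p$, with $p=\sum\ell_\lambda n_\lambda+\pi'$. The divisor is $D_\ell((n_\lambda)_\lambda)+O(N)$. This is $\gtrsim N^2$ in modulus except in two cases.
\begin{itemize}
\item If $\ell\equiv0$, then $p=\pi'$ and the divisor is $\ell'\cdot\omega-\omega(\pi')+o(1)$. The main term can vanish only if $\ell'=e_k$ for some $k\in\cK$. But then $p=k$ is not normal.
\item If $\ell\equiv e_\lambda$, then $p=n_\lambda+\pi'$, and $\ell'\ne0$ because $p$ is normal. Since $\pi'$ is horizontal, $|p|^2-|n_\lambda|^2\in\Z$. So the divisor lies in $\ell'\cdot\omega+\Z+o(1)$, and $\ell'\cdot\omega\notin\Z$.
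\end{itemize}
Finally, a cubic monomial $z_{n_\lambda}^\sigma z_{n_\mu}^{\sigma'}\bar z_p$ has divisor $D_{\tilde\ell}((n_\lambda)_\lambda)+O(1)$, where $\tilde\ell:=\sigma e_\lambda+\sigma'e_\mu\ne0$. We have $\tilde\ell\not\equiv0$ since $|\tilde\ell|_1=2$. Also $\tilde\ell$ is not congruent to a basis vector, since its entries have even sum. This proves (P3).

\smallskip\noindent\emph{Step 4. Proof of {\rm(P4)}.}
Let the normal factors be $\bar z_p\bar z_q$, with $|p|\le|q|$.

If there is no high factor, only finitely many such monomials have divisor $\le1$. A divisor can vanish only if $\ell'=e_k+e_{k'}$ with $|p|=k$ and $|q|=k'$. Then $p+q=(k+k',0)$ forces $p=(k,0)$, which is not normal. If the high factor is $\bar z_n$, the divisor is $\gtrsim N^2$.

If the high factor is $z_n$, the divisor is
\[
\Omega(\beta)=\omega(n)+\ell'\cdot\omega-\omega(p)-\omega(q),\qquad p+q=n+\pi' .
\]
The inequality $|\Omega|\le1$ implies $q-p\in\mathcal S(n-\pi')$. By \eqref{S1}, only a list of $d_N$ monomials has to be considered, and the list does not depend on $\beta\in J$.

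Suppose that $\ell'=e_k$ and $|p|=k$. Since $\alpha$ is irrational and $p$ is normal, $p=(-k,0)$. With $v$ the first coordinate of $n$, we get $\Omega=-4k(v+k)+o(1)$, and $|\Omega|\ge1$ by (P1).

In all other cases, use $|q|\gtrsim N$ to write
\[
\pa_\beta\Omega=\pa_\beta\big(\ell'\cdot\omega-\omega(p)\big)+O(N^{-2}).
\]
At a generic $\beta_0$ the main term is non-zero for each $p$, and so is its limit as $|p|\to\infty$. The second derivatives are uniformly bounded. Hence $|\pa_\beta\Omega|\gtrsim1$ on an interval around $\beta_0$, uniformly in the monomial and in large $N$. In this interval, the set of $\beta$ for which some divisor of the list is $<\gamma_N$ has measure $\lesssim d_N\gamma_N$. This is summable over $N\in2^{\mathbb N}$. Countably many such intervals cover the generic $\beta$, so the Borel--Cantelli lemma gives (P4).

\smallskip\noindent\emph{Step 5. Proof of {\rm(P5)}.}
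Let $\sigma=+$, and suppose that both divisors are $\le1$. Their difference is the divisor of $z_qz_{n'}\bar z_{q+n'}$. Thus $\langle q,n-q\rangle$ and $\langle q,n'\rangle$ are bounded by $C_0$, and $q_2=0$ by \eqref{S2}. The first divisor then lies in $\Z-\omega(q)+o(1)$. By \eqref{nonint} it is $\ge c$, if $c$ is small.

Let $\sigma=-$. By \eqref{S1}, the pair $(p,q)$ belongs to a list of $d_N$ elements which does not depend on $\beta$. The second divisor is $\omega(n)-\omega(n')-\omega(p)-\omega(q-n')$. Its derivative in $\beta$ is bounded above by a negative constant. We conclude by the Borel--Cantelli lemma as before. \qed

\section{Normal form}

We fix $(\alpha,\beta)\in\mathfrak A$ and take $\Lambda$ from Proposition \ref{freq}. The Poisson bracket is
\[
\{P,Q\}:=-\ii\sum_j(\pa_{z_j}P\,\pa_{\bar z_j}Q-\pa_{\bar z_j}P\,\pa_{z_j}Q).
\]

\subsection{The change of variables}

\begin{proposition}{\bf (Birkhoff normal form).}\label{BNF}
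For large $N$ there is a symplectic map $\Phi$, defined together with its inverse for $\|z\|_{\ell^1}\le N^{-1/40}$, with the following properties. The maps $\Phi^{\pm1}$ preserve every $h^\sigma$, $\sigma\geq0$, and
\begin{equation}\label{close}
\|\Phi^{\pm1}(z)-z\|_E\le\tfrac12\|z\|_E,\qquad E=\ell^1,\ h^{3/2},\ h^2,\ h^s .
\end{equation}
If $\Phi(z(t))$ is a smooth orbit of $H$, then
\begin{equation}\label{nfeq}
\ii\dot z=\pa_{\bar z}(H_2+Z)+\mathcal R(z),\qquad\|\mathcal R(z)\|_{\ell^2}\le N^{o(1)}\|z\|_{\ell^1}^R .
\end{equation}
Here $Z=Z_3+\dots+Z_R$, $\|Z_n\|\le N^{o(1)}$, and all monomials of $Z$ have divisor $<\gamma_N$.
\end{proposition}

\begin{proof}
This is the usual construction, see for instance \cite{BFM}. Let $P$ have degree $n$, and let $X_P=-\ii\pa_{\bar z}P$. The momentum condition and Young's inequality give
\begin{equation}\label{tame}
\|\{P,Q\}\|\lesssim\|P\|\|Q\|,\qquad\|X_P(z)\|_E\lesssim\|P\|\|z\|_{\ell^1}^{n-2}\|z\|_E
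\end{equation}
for $E=\ell^1$ or $E=h^\sigma$, $\sigma\ge0$. Likewise $dX_P(z)$ has norm $\lesssim\|P\|\|z\|_{\ell^1}^{n-2}$ on $\ell^1$ and on $\ell^2$.

For $n=3,\dots,R$ in turn, take the terms of degree $n$ of the current Hamiltonian whose divisor $\Omega$ satisfies $|\Omega|\ge\gamma_N$. Multiply each of them by $\ii/\Omega$, and call $\chi_n$ the sum. The time-one flow of $\chi_n$ removes these terms. There are finitely many steps, so all the polynomials which appear have norm at most $\gamma_N^{-C}=N^{o(1)}$. By \eqref{tame}, the composition $\Phi$ of the flows preserves $h^\sigma$ and satisfies \eqref{close}, and $(d\Phi)^{\pm1}$ is bounded on $\ell^2$. The bound on $\mathcal R$ follows from Taylor's formula along the flows and from \eqref{taylor}.
\end{proof}

\subsection{The quartic terms}
The polynomial $Z_4$ consists of the terms of
\begin{equation}\label{Z4}
H_4+\tfrac12\{H_3+Z_3,\chi_3\}
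\end{equation}
with divisor $<\gamma_N$. By (P2), these include all resonant terms. A quartic monomial arises in the bracket through a \emph{splitting}: its factors are divided into two pairs, and these are completed to cubic monomials by $z_q$ and $\bar z_q$. By the momentum condition there are at most six splittings. The two cubic divisors add up to the quartic one. If both are at least $\Omega_0$, the splitting contributes $O(1/\Omega_0)$.

For $k\in\cK$ and $1\le i\le G$ put $s_k:=\sqrt{k^2+2\beta}$ and
\begin{equation}\label{Gamma}
\Gamma_{ik}:=\frac{f_3^2}{2iM}\cdot\frac k{s_k}\cdot\frac1{iM+\beta/(2iM)-s_k}.
\end{equation}

\begin{lemma}\label{quartic}
$(i)$ The terms of $Z_4$ with two high factors and two normal factors of equal sign have coefficients $O(1)$.

$(ii)$ Write $z_\lambda:=z_{n_\lambda}$. Up to errors $O(N^{-2})$ in the coefficients, the part of $Z_4$ with four high factors is
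\[
Z_\Lambda:=f_0\Big(\sum_V|z_\lambda|^2\Big)^2-\frac{f_4}4\sum_V|z_\lambda|^4+2f_4\sum_{i=1}^G\operatorname{Re}\big(z_{\sa_{i-1}}z_{\sbb_i}\bar z_{\sa_i}\bar z_{\scc_i}\big),
\]
where $f_0:=c_4+f_4/2$.

$(iii)$ There are constants $L_k$, $k\in\cK$, such that the coefficient of $|z_k|^2|z_\lambda|^2$ in $Z_4$ is $L_k+\Gamma_{ik}+o(1)$ if $\lambda=\scc_i$, and $L_k+o(1)$ for the other labels.
\end{lemma}

\begin{proof}
$(i)$ Let the normal factors have sign $-$. The quartic divisor is $o(1)$, so it suffices to show that in each splitting one cubic divisor is $\ge c$. If the two high factors are paired together, use (P3). Otherwise one of the cubic monomials is $z_n^\pm\bar z_p\bar z_q$ with $n\in\Lambda$. With the sign $-$ its divisor is $\gtrsim N^2$. With the sign $+$ it is $\ge c$ by (P5).

$(ii)$ By (P3), the bracket contributes $O(N^{-2})$, and only the monomials with $\ell=0$ or $\ell=\pm r_i$ occur. Their coefficients in $H_4$ are read from \eqref{H34}, since $\vartheta_n=O(N^{-2})$ on $\Lambda$.

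$(iii)$ Let $n=n_\lambda$, with first coordinate $v$. The coefficient of $|z_k|^2|z_n|^2$ in $H_4$ is a fixed continuous function of $(\vartheta_k,\vartheta_n)$. So it tends to a limit $L_k$ which does not depend on $\lambda$.

In the bracket, $z_k$ cannot be paired with $\bar z_k$, as there is no zero mode. The monomials $z_k^\pm z_nz_{-n\mp k}$ and their conjugates contribute $O(N^{-2})$. There remain $z_k^\pm z_n\bar z_{n\pm k}$ and their conjugates. By \eqref{bog} and \eqref{H34}, their coefficients in $H_3$ and their divisors are
\[
C_\pm=f_3e^{-\vartheta_k}+o(1),\qquad\Omega_\pm=\pm(\omega(k)-2vk)-k^2+o(1).
\]
We have $|\Omega_\pm|\ge c$ by (P3), and these monomials contribute $C_+^2/\Omega_++C_-^2/\Omega_-$ to \eqref{Z4}. If $|v|\ge cN$, this is $o(1)$. If $v=iM$, use $\omega(k)=ks_k$ and $e^{-2\vartheta_k}=k/s_k$. The limit is
\[
f_3^2\,\frac k{s_k}\cdot\frac{2k^2}{(ks_k-2vk)^2-k^4}=f_3^2\,\frac k{s_k}\cdot\frac1{2v^2+\beta-2vs_k}=\Gamma_{ik}.\qedhere
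\]
\end{proof}

\subsection{Tuning the resonances}
By (P3), $Z$ has no term with exactly one normal factor, and its terms without normal factors are resonant. The latter depend on the low modes only through the actions $I_k:=|z_k|^2$. Those of degree two in the high modes, together with $H_2$, give an expression
\[
\sum_{\lambda\in V}\Omega_\lambda(I)\,|z_\lambda|^2,
\]
where $\Omega_\lambda$ is a real polynomial and $\Omega_\lambda(0)=\omega(n_\lambda)$. Set
\[
\delta:=N^{-1/20}.
\]

\begin{lemma}\label{tune}
Let $M$ be large enough, depending only on $G$ and $\beta$. For large $N$, and for any $\varsigma\in\R^G$ with $|\varsigma_i|\le N^{-1}$, there is $I^0\in[\frac12\delta^2,\frac32\delta^2]^\cK$ such that
\[
r_i\cdot\Omega(I^0)=\varsigma_i,\qquad i=1,\dots,G .
\]
\end{lemma}

\begin{proof}
Put $I=\delta^2\zeta$ with $\zeta\in[\frac12,\frac32]^\cK$. The terms of $\Omega_\lambda$ of degree at least two are $O(N^{o(1)}\delta^4)$. The constants $L_k$ cancel in $r_i\cdot\Omega$, since the entries of $r_i$ add up to zero. As $N^{-1/8}=o(\delta^2)$, (P2) and Lemma \ref{quartic}$(iii)$ give, uniformly in $\zeta$,
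\[
\delta^{-2}\big(r_i\cdot\Omega(I)-\varsigma_i\big)=-\sum_k\Gamma_{ik}\zeta_k+o(1).
\]
Let $M\to\infty$ in \eqref{Gamma}. Then $2iMf_3^{-2}\Gamma_{ik}$ tends to $\mp1$ if $k=iM\pm1$, and to $0$ for the other $k\in\cK$. So for large $M$,
\[
\Big|2iMf_3^{-2}\sum_k\Gamma_{ik}\zeta_k-(\zeta_{iM-1}-\zeta_{iM+1})\Big|\le\frac14 .
\]
Set $\zeta_{iM+1}=1$ for all $i$. The $i$-th equation then has opposite signs on the faces $\zeta_{iM-1}=\frac12$ and $\zeta_{iM-1}=\frac32$. The Poincar\'e--Miranda theorem gives a solution.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{The finite dimensional model}
After the tuning, the high modes will be governed by the Hamiltonian
\[
\mathcal H(b):=\sum_{i=1}^Gd_i|b_{\scc_i}|^2+Z_\Lambda(b),\qquad b\in\C^V,
\]
in which the real numbers $d_i$ are at our disposal.

\begin{lemma}{\bf (Transfer along the chain).}\label{toy}
For every $G\ge1$ there are $d_1,\dots,d_G$, a time $\tau>0$ and a solution of $\ii\dot b=\pa_{\bar b}\mathcal H$ such that
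\[
b_{\sa_0}(0)=b_{\sbb_i}(0)=1,\quad b_{\sa_i}(0)=0\quad(1\le i\le G),\qquad|b_{\sa_G}(\tau)|\ge\tfrac34 .
\]
\end{lemma}

\begin{proof}
We first study the real system
\begin{equation}\label{real}
\dot p_i=\mu_ip_{i-1}q_i-\mu_{i+1}p_{i+1}q_{i+1}\quad(0\le i\le G),\qquad\dot q_i=-\mu_ip_{i-1}p_i\quad(1\le i\le G),
\end{equation}
where $\mu_0=\mu_{G+1}=0$. The initial data are $p_0=1$ and $q_i=1$, $p_i=0$ for $i\ge1$. The quantities $\sum p_i^2$ and $q_i^2+\sum_{n\ge i}p_n^2$ are constant and equal to $1$. We claim that $p_G(1)>4/5$ for suitable $\mu_1,\dots,\mu_G>0$.

Uniqueness gives $p_0=q_1$. For $G=1$ we get $p_1=\tanh(\mu_1t)$, and the claim holds. For $G\ge2$, take for $\mu_2,\dots,\mu_G$ the constants which work for $G-1$. We have $q_2^2=p_0^2+p_1^2$, and hence $q_2\ge e^{-\mu_2t}$. The ratio $y:=p_1/q_2$ solves
\[
\dot y=(\mu_1q_2-\mu_2p_2)(1-y^2),\qquad y(0)=0 .
\]
So $y\to1$ in $L^1(0,1)$ as $\mu_1\to\infty$. Substitute $p_1=yq_2$ in the equations for $(p_i,q_i)_{i\ge2}$. For $y=1$ these are the system of length $G-1$, with its first two unknowns identified. The claim follows by continuous dependence.

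We return to $\mathcal H$. The term with $f_0$ produces only a common phase rotation, and can be dropped. For large $B$ choose
\[
b_{\scc_i}(0):=-\ii B\mu_i/f_4,\qquad d_i:=\tfrac12f_4|b_{\scc_i}(0)|^2 .
\]
The quantities $\sum|b_{\sa_i}|^2$, $|b_{\sbb_i}|^2+\sum_{n\ge i}|b_{\sa_n}|^2$ and $|b_{\sbb_i}|^2+|b_{\scc_i}|^2$ are conserved. Hence $|b_{\sa_i}|,|b_{\sbb_i}|\le1$, and $d_i-\frac12f_4|b_{\scc_i}|^2=O(1)$ uniformly in $B$. It follows that $\dot b_{\scc_i}=O(B)$, so $b_{\scc_i}=b_{\scc_i}(0)+O(1)$ up to the time $\tau:=1/B$. In the time variable $Bt$ the other equations become
\[
b_{\sa_i}'=\mu_ib_{\sa_{i-1}}b_{\sbb_i}-\mu_{i+1}b_{\sa_{i+1}}\bar b_{\sbb_{i+1}}+O(B^{-1}),\qquad
b_{\sbb_i}'=-\mu_i\bar b_{\sa_{i-1}}b_{\sa_i}+O(B^{-1}).
\]
As $B\to\infty$, their solution converges on $[0,1]$ to that of \eqref{real}.
\end{proof}

\subsection{Control of the full solution}

\begin{proposition}\label{reduced}
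Let $(\alpha,\beta)\in\mathfrak A$, and let $f$ satisfy $f(1)=0$, $f'(1)=\beta$ and \eqref{f34}. Let $s>1$ and $K>1$. For every large $N\in2^{\mathbb N}$ and every $\e\in[N^{-1/21},1]$ there is a smooth solution \eqref{zero} of \eqref{NLS} on an interval $[0,T]$, with
\[
\|u(0)\|_{H^s}\le\e,\quad\|u(T)\|_{H^s}\ge K\e,\quad\sup_{[0,T]}\|u\|_{L^\infty}\lesssim N^{-1/20},\quad T\lesssim\e^{-2}N^{2s}.
\]
\end{proposition}

In the rest of this subsection $z$ denotes the coordinates of Proposition \ref{BNF}, and $w$ is the restriction of $z$ to the normal modes. By \eqref{bog} and \eqref{close},
\begin{equation}\label{Cs}
C_s^{-1}\|z\|_{h^s}\le\|u\|_{H^s}\le C_s\|z\|_{h^s},
\end{equation}
where $C_s\ge1$ depends only on $s,\alpha,\beta$. The parameters are fixed in the following order.
\begin{itemize}
\item $G$ is such that $G^{(s-1)/2}\ge2^{s+3}C_s^2K$.
\item $d_i$, $\tau$ and $b$ are given by Lemma \ref{toy}, and $\eta$ satisfies $\eta^s\max_i|b_{\scc_i}(0)|\le1$.
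\item $M$ is given by Lemma \ref{tune}, and $R:=\lceil600(s+1)\rceil$.
\end{itemize}
Then we take $N$ large and put
\[
a:=\frac{\e}{2^{s+2}C_s\sqrt G\,N^s},\qquad T:=\tau a^{-2}.
\]
Note that $N^{-s-1}\le a\le N^{-1}$, and hence $\delta^R\le a^{30}$. By Lemma \ref{tune} there is $I^0$ with
\begin{equation}\label{tuned}
r_i\cdot\Omega(I^0)=-a^2d_i,\qquad i=1,\dots,G .
\end{equation}
We consider the smooth solution with initial data
\[
z_k(0)=\sqrt{I^0_k}\quad(k\in\cK),\qquad z_\lambda(0)=a\,b_\lambda(0)\quad(\lambda\in V),\qquad w(0)=0 .
\]

\begin{lemma}{\bf (Main bootstrap).}\label{boot}
Suppose that the solution exists on $[0,t_*]$, $t_*\le T$, and that on this interval
\begin{equation}\label{bh}
\max_\cK|z_k|\le2\delta,\qquad\sum_V|z_\lambda|^2\le4a^2\sum_V|b_\lambda(0)|^2,\qquad\|w\|_{h^{3/2}}\le a^3 .
\end{equation}
Then, uniformly on $[0,t_*]$,
\begin{equation}\label{bc}
|z_k|^2=I_k^0+o(\delta^2),\qquad|z_\lambda(t)|=a\big(|b_\lambda(a^2t)|+o(1)\big),\qquad\|w\|_{h^{3/2}}=o(a^3).
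\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bh}, $\|w\|_{\ell^1}\lesssim a^3$ and $\|z\|_{\ell^1}\lesssim\delta$. So \eqref{nfeq} holds, with $\|\mathcal R\|_{\ell^2}\le a^{29}$.

\smallskip\noindent\emph{The $\ell^2$ norm of $w$.}
We sort the monomials of $Z$ by their normal factors. None has exactly one. Those with none, or with two of opposite signs, commute with $\|w\|_{\ell^2}^2$. Those with two of equal sign have at least two high factors, by (P4). In degree four their coefficients are bounded, by Lemma \ref{quartic}$(i)$. In higher degree they contain a further factor $O(\delta)$. The monomials with three or more normal factors are estimated by Young's inequality. Altogether,
\[
\frac d{dt}\|w\|_{\ell^2}^2\lesssim\big(a^2+N^{o(1)}\delta a^2+N^{o(1)}\|w\|_{\ell^1}\big)\|w\|_{\ell^2}^2+a^{29}\|w\|_{\ell^2}.
\]
The factor in brackets is $O(a^2)$, and $a^2T=\tau$. Gronwall's lemma gives
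\begin{equation}\label{wl2}
\|w\|_{\ell^2}\lesssim a^{27}.
\end{equation}

\smallskip\noindent\emph{A polynomial bound in $H^2$.}
Let $\varrho:=|\psi|^2$. From \eqref{NLS} we get
\[
\frac d{dt}\|\pa_t\psi\|_{L^2}^2=2\int f'(\varrho)\,\pa_t\varrho\,\operatorname{Im}(\psi\,\pa_t\bar\psi),\qquad
\operatorname{Im}(\psi\,\pa_t\bar\psi)=-\tfrac12\Delta\varrho+|\nabla\psi|^2+\varrho f(\varrho).
\]
Hence the modified energy $\mathcal E:=\|\pa_t\psi\|_{L^2}^2-\frac12\int f'(\varrho)|\nabla\varrho|^2$ satisfies
\[
\dot{\mathcal E}=\int\pa_t\varrho\,\Big(\tfrac12f''(\varrho)|\nabla\varrho|^2+2f'(\varrho)|\nabla\psi|^2+2\varrho f(\varrho)f'(\varrho)\Big).
\]
By \eqref{bh} and \eqref{close}, $\psi$ is bounded and
\[
\|\nabla\psi\|_{L^4}\lesssim\|\psi\|_{H^{3/2}}\lesssim1+aN^{3/2}\lesssim N^{1/2}.
\]
So $|\dot{\mathcal E}|\lesssim N\|\pa_t\psi\|_{L^2}$ and $\mathcal E=\|\pa_t\psi\|_{L^2}^2+O(N)$. Initially $\|\pa_t\psi\|_{L^2}\lesssim1+aN^2\lesssim N$. It follows that $\|\pa_t\psi\|_{L^2}\lesssim N(1+T)\lesssim a^{-3}$. By the equation and \eqref{close}, $\|z\|_{h^2}\lesssim a^{-3}$. Interpolating with \eqref{wl2},
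\[
\|w\|_{h^{3/2}}\le\|w\|_{\ell^2}^{1/4}\|w\|_{h^2}^{3/4}\lesssim a^{27/4-9/4}=a^{9/2}.
\]

\smallskip\noindent\emph{The excited modes.}
By \eqref{wl2}, the remainder and the monomials with normal factors contribute $O(a^{29})$ to the equations for the low and high modes. The resonant monomials commute with the actions $I_k$. Thus $I(t)=I^0+O(a^{27})$, which is the first assertion in \eqref{bc}. It also gives $\Omega_\lambda(I(t))=\Omega_\lambda(I^0)+O(a^{26})$.

A resonant monomial has an even number of high factors and an even number of low factors. If it has at least four high factors and degree larger than four, it contributes $O(N^{o(1)}\delta^2a^3)$ to $\dot z_\lambda$. By Lemma \ref{quartic}$(ii)$,
\[
\ii\dot z_\lambda=\Omega_\lambda(I^0)z_\lambda+\pa_{\bar z_\lambda}Z_\Lambda+o(a^3).
\]
Let $\tilde\Omega:=\Omega(I^0)-a^2\sum_id_ie_{\scc_i}$. By \eqref{tuned}, $r_i\cdot\tilde\Omega=0$ for all $i$, so $Z_\Lambda$ is invariant under the rotations generated by $\tilde\Omega$. Write $z_\lambda(t)=a\,e^{-\ii\tilde\Omega_\lambda t}\,\tilde b_\lambda(a^2t)$. Then
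\[
\ii\tilde b'=(\pa_{\bar b}\mathcal H)(\tilde b)+o(1),\qquad\tilde b(0)=b(0).
\]
The function $\tilde b$ is bounded, and neither $\mathcal H$ nor $\tau$ depends on $N$. Therefore $\tilde b=b+o(1)$ on $[0,a^2t_*]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduced}]
Since $\sum|b_\lambda|^2$ is conserved, \eqref{bc} strictly improves \eqref{bh}. By continuity, the solution is smooth on $[0,T]$ and satisfies \eqref{bc} there. In particular $\|u\|_{L^\infty}\lesssim\delta$.

By (P1) and the choice of $\eta$,
\[
\|z(0)\|_{h^s}\le C\delta+aN^s\big(4^s(G+1)+G\big)^{1/2}\le C\delta+2^{s+1}\sqrt G\,aN^s .
\]
As $\delta=o(\e)$, \eqref{Cs} gives $\|u(0)\|_{H^s}\le\e$. At the final time $|z_{\sa_G}|\ge a/2$ and $|n_{\sa_G}|\ge\sqrt G\,N$. Hence
\[
\|u(T)\|_{H^s}\ge\frac{aN^sG^{s/2}}{2C_s}=\frac{G^{(s-1)/2}}{2^{s+3}C_s^2}\,\e\ge K\e .\qedhere
\]
\end{proof}

\subsection{Proof of the main results}

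\begin{proof}[Proof of Theorem \ref{main}]
The map $(\nu_1,\nu_2)\mapsto(\alpha,\beta)$ defined by \eqref{param} is a diffeomorphism of $(0,\infty)^2$. So $(\alpha,\beta)\in\mathfrak A$ for almost every $\nu$.

Let $C_1\ge1$ be the constant of Lemma \ref{equiv}. Apply Proposition \ref{reduced} with $C_1^2K$ and $\e/C_1$ in place of $K$ and $\e$, and with $N\ge(C_1/\e)^{21}$ large enough. The Madelung transform gives a smooth solution of \eqref{QHD}. It satisfies \eqref{growth}, the last bound because $N^{-1/20}=o(\e)$.

If $\e$ is small, we can take for $N$ the least power of two above $(C_1/\e)^{21}$. Then $T\lesssim\e^{-2-42s}$. Since $s>1$, this is at most $\e^{-44s}$ for $\e\le\e_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\mm>0$, the substitution
\[
\Psi=\sqrt\mm\,e^{-\ii\mm t}\,\psi(t/\nu_1^2,\;x_1/\nu_1,\;x_2/\nu_2)
\]
reduces \eqref{cubic} to \eqref{NLS} with $f(r)=\beta(r-1)$ and $\beta=\nu_1^2\mm$. Here $f_3=f_4=2\beta$. By Fubini's theorem, for almost every $\nu$ we have $(\alpha,\beta)\in\mathfrak A$ for almost every $\mm$. For these $\mm$ the assertion follows from Proposition \ref{reduced}, taking $\theta(0)=0$. Such $\mm$ can be chosen arbitrarily small, which gives the case $\mm=0$.
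\end{proof}

\end{document}
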